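\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\bx}{\mathbf x}
\newcommand{\bB}{\mathbf B}
\newcommand{\be}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{On monotonicity for $W^{s,p}$-harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1<p<2$, any $s\in(0,1)$ and any dimension, stationary points of the
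$W^{s,p}$-energy obey a monotonicity formula. Such a formula was available only
for $p=2$, and finding one for other exponents was an open question. The threshold
$p=2$ is sharp: for every $p>2$ and $s<2/p$ there is a stationary
$W^{s,p}$-harmonic map with non-homogeneous tangent maps.

For $1<p<2$ the formula leads to partial regularity of stationary
$W^{s,p}$-harmonic maps into any closed manifold, with the optimal dimension of
the singular set when $sp\ne1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $1<p<\infty$, $0<s<1$, and abbreviate $\sigma\coloneqq sp$. For a bounded open
set $\Omega\subset\R^n$ and a map $u\colon\R^n\to\R^L$, consider
\[
E(u,\Omega)\coloneqq
\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}
\frac{|u(x)-u(y)|^p}{|x-y|^{n+\sigma}}\dd x\dd y .
\]
A map of finite energy is \emph{stationary} in $\Omega$ if
\[
\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}
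E\big(u\circ(\id+\tau X)^{-1},\Omega\big)=0
\qquad\forall X\in C_c^\infty(\Omega,\R^n).
\]
Let $\cN\subset\R^L$ be a smooth closed submanifold with nearest point projection
$\pi_\cN$. A map $u\colon\R^n\to\cN$ of finite energy is \emph{$W^{s,p}$-harmonic}
in $\Omega$ if it is critical for the variations $\pi_\cN(u+\tau\phi)$,
$\phi\in C_c^\infty(\Omega,\R^L)$. Minimizers have both properties. A
\emph{tangent map} at $x_0$ is an $L^p_{\rm loc}$-limit of $u(x_0+r_k\,\cdot)$ with
$r_k\to0$.

The theory of stationary harmonic maps \cite{Evans,Bethuel,Lin} starts from the
monotonicity formula. For $p\ne2$ and $\sigma<n$ this starting point has been
missing, which left three questions about stationary $W^{s,p}$-harmonic maps open.
\begin{itemize}
\item Is there a scale-invariant local energy that is monotone in the radius?
\item Are tangent maps homogeneous?
\item How large can the singular set be?
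\end{itemize}
The first one is posed by Vincent \cite[Section 1]{Vincent}, who calls it
``an interesting and apparently very difficult open question''. The obstacle, as
Mazowiecka and Schikorra explain in \cite[Section 1]{MS23}, is that the extension
method applies only to quadratic energies. For those, Millot--Sire and
Millot--Pegon--Schikorra proved the following.

\begin{theorem}[\cite{MSire,MPS}]
Let $p=2$, $n>2s$, and let $\cN$ be a sphere. A stationary $W^{s,2}$-harmonic map
satisfies a monotonicity formula and is smooth outside a closed set. This set has
dimension at most $n-1$ if $s<\frac12$, is $\mathcal H^{n-1}$-null if $s=\frac12$,
and has dimension at most $n-2$ if $s>\frac12$.
\end{theorem}

The results for $p\neq2$ work around the missing formula. In the critical case
$\sigma=n$ there is regularity for critical points into spheres and homogeneous
targets \cite{S15,MS18,KNS}, and for minimizers \cite{MS23}. For $\sigma$ slightly
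below $n$, \cite{Vincent} gives partial regularity of minimizers into targets of
simple topology.

We show that the answers change at $p=2$. To write down the monotone quantity, let
$\bx=(x,z)\in\R^n\times(0,\infty)$, identify $\R^n$ with $\R^n\times\{0\}$, and
denote by $\bB_r(x_0)$ and $\bB_r^+(x_0)$ the open ball and upper half-ball in
$\R^{n+1}$.

\begin{definition}[Local energy]\label{def:theta}
Let $P(\bx,y)\coloneqq c\,z^\sigma(|x-y|^2+z^2)^{-\frac{n+\sigma}2}$, normalized by
$\int P(\bx,y)\dd y=1$. Define the symmetric $(n+1)\times(n+1)$ matrix
\[
S_u(\bx)\coloneqq-\frac{z^{1-\sigma}}2\int_{\R^n}\int_{\R^n}
\nabla_\bx P(\bx,y)\otimes\nabla_\bx P(\bx,y')\,|u(y)-u(y')|^p\dd y\dd y'
\]
and set
\[
\Theta_u(x_0,r)\coloneqq r^{\sigma-n}\int_{\bB_r^+(x_0)}\tr S_u\dd\bx .
\]
\end{definition}

Our main theorem says that for $p<2$ this quantity is monotone and measures the
energy.

\begin{theorem}\label{th:mono}
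Let $1<p<2$, $0<s<1$, $n\ge1$. Let $u\colon\R^n\to\R^L$ satisfy
$E(u,\Omega)<\infty$, and let $B_{3R}(x_0)\subset\Omega$. Then $S_u$ is positive
semidefinite and
\begin{equation}\label{eq:compare}
R^{\sigma-n}[u]^p_{W^{s,p}(B_{R/3}(x_0))}\lesssim\Theta_u(x_0,R)
\lesssim R^{\sigma-n}E(u,B_{2R}(x_0)).
\end{equation}
If $u$ is stationary in $\Omega$, then for $0<r<R$
\begin{equation}\label{eq:mono}
\Theta_u(x_0,R)-\Theta_u(x_0,r)
=2\int_{\bB_R^+(x_0)\setminus\bB_r^+(x_0)}
\frac{(\bx-x_0)\cdot S_u(\bx)(\bx-x_0)}{|\bx-x_0|^{n-\sigma+2}}\dd\bx\ \ge0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{co:tangent}
Let $1<p<2$, let $u\colon\R^n\to\cN$ be stationary in $\Omega$, and let
$x_0\in\Omega$. Every sequence $r_k\to0$ has a subsequence that yields a tangent
map at $x_0$, and every tangent map is $0$-homogeneous.
\end{corollary}

No such formula exists beyond $p=2$.

\begin{theorem}\label{th:spiral}
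Let $p>2$, $0<s<\frac2p$, $n\ge2$. There are an embedded two-torus
$\cN\subset\R^8$, a one-parameter group $(O_\tau)$ of orthogonal maps preserving
$\cN$, and a map $u\colon\R^n\to\cN$, stationary and $W^{s,p}$-harmonic in every
ball, such that
\[
u(e^\tau x)=O_\tau u(x)\qquad\forall\tau\in\R,
\]
and no tangent map of $u$ at $0$ is $0$-homogeneous.
\end{theorem}

Indeed, any local energy that is invariant under dilations of the domain and
rotations of the target takes the same value for this $u$ on all balls $B_r(0)$.
Its increments therefore cannot control the deviation from homogeneity, as those in
\eqref{eq:mono} do. For $n=2$, Theorems \ref{th:mono} and \ref{th:spiral} cover all
$p\ne2$ and $s$ with $\sigma<n$. For $n\ge3$ we do not treat the range $p>2$,
$2\le\sigma<n$.

The monotonicity formula gives a counterpart of the theorems of Evans and Bethuel.

\begin{theorem}\label{th:partial}
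Let $1<p<2$, $0<s<1$, $\sigma\le n$, and let $\cN$ be any smooth closed
submanifold of $\R^L$. If $u\colon\R^n\to\cN$ is stationary and $W^{s,p}$-harmonic
in $\Omega$, then $u$ is locally H\"older continuous in $\Omega\setminus\Sigma$ for
a relatively closed set $\Sigma$ with $\mathcal H^{n-\sigma}(\Sigma)=0$. Moreover,
\begin{itemize}
\item if $\sigma<1$, then $\dim_{\mathcal H}\Sigma\le n-1$, and $\Sigma$ is locally
finite for $n=1$;
\item if $\sigma>1$, then $\dim_{\mathcal H}\Sigma\le n-2$, and $\Sigma$ is locally
finite for $n=2$.
\end{itemize}
Both dimension bounds are attained by maps into $\mathbb S^1$.
\end{theorem}

Regularity of critical points into general targets for $\sigma=n$ is listed as open
in \cite[Section 1]{MS23}. For $n=1$ and $s=\frac12$ it is a theorem of Da Lio and
Rivi\`ere \cite{DLR}. Our proof covers $n=1$ and $s>\frac12$, with no stationarity
assumption.

\begin{corollary}\label{co:line}
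For $n=1$ and $s\in(\frac12,1)$, every $W^{s,1/s}$-harmonic map into a closed
manifold is locally H\"older continuous in $\Omega$.
\end{corollary}

\subsection*{Outline}
The idea comes from Martino, Mazowiecka and Schikorra \cite{MMS}. To find the
minimizers among maps $u\colon\mathbb S^1\to\mathbb S^1$ of given degree, they
expand $|a-b|^p$ in a Fourier series on the target. This turns the
$W^{1/p,p}$-energy of $u$ into a sum of $H^{1/2}$-energies of the powers $u^k$, with
positive coefficients when $p<2$. We replace the powers by the functions
$e^{\ii\xi\cdot u}$ and obtain in Section \ref{s:prelim}, for any target,
\[
E(u,\Omega)=c\int_{\R^L}Q\big(e^{\ii\xi\cdot u},\Omega\big)
\frac{\mathrm d\xi}{|\xi|^{L+p}},
\]
where $Q$ is the $H^{\sigma/2}$-energy. The functions $e^{\ii\xi\cdot u}$ need not
be stationary. But the expansion commutes with changes of variables in the domain,
so their first variations cancel after integration in $\xi$. This proves Theorem
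\ref{th:mono} in Section \ref{s:mono}.

Section \ref{s:eps} contains an $\eps$-regularity theorem, which uses Theorem
\ref{th:mono} to classify blow-up limits. Theorem \ref{th:partial} follows in
Section \ref{s:sing}, and the examples are built in Section \ref{s:examples}.

\subsection*{Notation}
Constants in $\lesssim$ may depend on $n,s,p,L,\cN$ and on integrability exponents.
We write
\[
\delta f\coloneqq f(x)-f(y),\qquad
\mathrm dK\coloneqq\frac{\mathrm dx\dd y}{|x-y|^{n+\sigma}},\qquad
J(a)\coloneqq|a|^{p-2}a,
\]
$p'\coloneqq\frac p{p-1}$, and
$L^q_\sigma\coloneqq L^q(\R^n,(1+|y|)^{-n-\sigma}\mathrm dy)$. The mean of $f$ over
$B$ is $(f)_B$, and $[f]_{\BMO(B)}$ is the supremum of $\fint_{B'}|f-(f)_{B'}|$ over
all balls $B'\subset B$. Finally, $m\coloneqq\dim\cN$ and $\Pi(a)$ is the orthogonal
projection onto $T_a\cN$.

\section{Preliminaries}\label{s:prelim}

By Fubini's theorem, $E(u,\Omega)<\infty$ implies $u\in L^p_\sigma$. Hence the
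integral defining $S_u(\bx)$ converges absolutely. We will use two elementary
estimates. Since $\cN$ is smooth and compact,
\begin{equation}\label{eq:normal}
|(I-\Pi(a))(a-b)|\lesssim|a-b|^2\qquad\forall a,b\in\cN .
\end{equation}
For $\eta\ge0$ and $\eta_+\coloneqq\max\{\eta(x),\eta(y)\}$,
\begin{equation}\label{eq:cutoff}
|\delta(\eta^pf)-\eta_+^p\,\delta f|
\le p\,\eta_+^{p-1}|\delta\eta|\,\big(|f(x)|+|f(y)|\big).
\end{equation}

\begin{lemma}[First variations]\label{la:var}
Let $1<p<\infty$ and $E(u,\Omega)<\infty$. For $X\in C_c^\infty(\Omega,\R^n)$,
\begin{equation}\label{eq:inner}
\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}E\big(u\circ(\id+\tau X)^{-1},\Omega\big)
=\iint|\delta u|^p\,q_X\dd K,
\end{equation}
where
\[
q_X(x,y)\coloneqq\Div X(x)+\Div X(y)-(n+\sigma)\frac{\delta X\cdot(x-y)}{|x-y|^2}.
\]
If $u$ maps into $\cN$, it is $W^{s,p}$-harmonic in $\Omega$ if and only if
\begin{equation}\label{eq:EL}
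\iint J(\delta u)\cdot\delta\varphi\dd K=0
\end{equation}
for all $\varphi=\Pi(u)\phi$, $\phi\in C_c^\infty(\Omega,\R^L)$. In that case
\eqref{eq:EL} holds for all $\varphi\in W^{s,p}\cap L^\infty$ with compact support
in $\Omega$ and $\varphi\in T_u\cN$ a.e.
\end{lemma}

\begin{proof}
For \eqref{eq:inner}, change variables and differentiate the kernel and the two
Jacobians. Note that $|q_X|\lesssim\|\nabla X\|_\infty$, and that $q_X=0$ unless $x$
or $y$ lies in the support of $X$. Equation \eqref{eq:EL} follows from
$\pi_\cN(u+\tau\phi)-u=\tau\Pi(u)\phi+O(\tau^2)$ in $W^{s,p}$. For the last claim,
the mollifications $\varphi_j$ converge to $\varphi$ in $W^{s,p}$ and boundedly a.e.
By dominated convergence, $\Pi(u)\varphi_j\to\varphi$ in $W^{s,p}$.
\end{proof}

From now until the end of Section \ref{s:sing} we assume $1<p<2$. In particular
$0<\sigma<2$.

\subsection{The quadratic energy and its extension}
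For bounded $f\colon\R^n\to\C$, let $f^e(\bx)\coloneqq\int P(\bx,y)f(y)\dd y$ be the
Caffarelli--Silvestre extension \cite{CS}, and put
\[
Q(f,\Omega)\coloneqq\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}
|\delta f|^2\dd K,\qquad
D(V,G)\coloneqq\int_Gz^{1-\sigma}|\nabla V|^2\dd\bx .
\]
We need the following standard linear facts. They do not require $f$ to solve any
equation.

\begin{lemma}[{\cite[Section 2]{MPS}, see also \cite[Section 7]{CRS}}]\label{la:ext}
Let $f$ be bounded with $Q(f,\Omega)<\infty$, let $B_{3R}(x_0)\subset\Omega$, and
write $G=\bB_R^+(x_0)$. Then
\begin{equation}\label{eq:extcompare}
\iint_{B_{R/3}(x_0)\times B_{R/3}(x_0)}|\delta f|^2\dd K
\lesssim D(f^e,G)\lesssim Q(f,B_{2R}(x_0)).
\end{equation}
Let $V\in H^1(G,z^{1-\sigma}\mathrm d\bx)$ agree with $f^e$ near
$\partial\bB_R(x_0)$, and let $g$ be its trace on $B_R(x_0)$, extended by $f$. Then,
with a constant $c_*=c_*(n,\sigma)>0$,
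\begin{equation}\label{eq:extmin}
Q(g,\Omega)-Q(f,\Omega)\le c_*\big(D(V,G)-D(f^e,G)\big).
\end{equation}
\end{lemma}

As in \cite{MSW}, the first variation of $Q$ can be computed in the half-space.

\begin{lemma}\label{la:extvar}
In the setting of Lemma \ref{la:ext}, let $a\in\R^n$,
$\phi\in C_c^\infty(\bB_R(x_0))$ and $X(x)\coloneqq\phi(x,0)(x-a)$. With
$M\coloneqq z^{1-\sigma}\operatorname{Re}(\nabla f^e\otimes\overline{\nabla f^e})$,
\[
\iint|\delta f|^2q_X\dd K
=c_*\int_G\Big(\big[(n-\sigma)\phi+(\bx-a)\cdot\nabla\phi\big]\tr M
-2\,\nabla\phi\cdot M(\bx-a)\Big)\dd\bx .
\]
\end{lemma}

\begin{proof}
For small $|\tau|$, the map $\Phi_\tau(\bx)\coloneqq\bx+\tau\phi(\bx)(\bx-a)$ is a
diffeomorphism of $G$. It multiplies $z$ by $1+\tau\phi$ and restricts to
$\id+\tau X$ on $\R^n$. By \eqref{eq:extmin}, the function
\[
\tau\mapsto c_*D(f^e\circ\Phi_\tau^{-1},G)-Q\big(f\circ(\id+\tau X)^{-1},\Omega\big)
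\]
has a minimum at $\tau=0$. As in \eqref{eq:inner}, the derivative of the $Q$-term at
$0$ is $\iint|\delta f|^2q_X\dd K$. Moreover
\[
D(f^e\circ\Phi_\tau^{-1},G)=\int_Gz^{1-\sigma}(1+\tau\phi)^{1-\sigma}
\big|\nabla f^e\,(\nabla\Phi_\tau)^{-1}\big|^2\det\nabla\Phi_\tau\dd\bx .
\]
Differentiating the three factors that depend on $\tau$ gives, in this order,
$(1-\sigma)\phi\tr M$, then $-2\phi\tr M-2\nabla\phi\cdot M(\bx-a)$, and
$[(n+1)\phi+(\bx-a)\cdot\nabla\phi]\tr M$. Their sum is the integrand in the claim.
\end{proof}

\subsection{Fourier expansion in the target}
The next identity plays the role of the Fourier series in \cite{MMS}. It is the
classical formula behind Schoenberg's embedding theorem \cite{Schoenberg}.

\begin{lemma}\label{la:fourier}
There is $c>0$ such that the measure $\mathrm d\nu\coloneqq c|\xi|^{-L-p}\mathrm d\xi$
satisfies
\[
|a-b|^p=\int_{\R^L}|e^{\ii\xi\cdot a}-e^{\ii\xi\cdot b}|^2\dd\nu(\xi)
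\qquad\forall a,b\in\R^L .
\]
\end{lemma}

\begin{proof}
The integral converges because $0<p<2$. As a function of $a-b$ it is rotation
invariant, $p$-homogeneous, and positive away from $0$.
\end{proof}

\begin{proposition}\label{pr:repr}
Let $E(u,\Omega)<\infty$, and set $f_\xi\coloneqq e^{\ii\xi\cdot u}$ and
$V_\xi\coloneqq f_\xi^e$. Then
\[
E(u,\Omega)=\int Q(f_\xi,\Omega)\dd\nu(\xi),\qquad
S_u=z^{1-\sigma}\int\operatorname{Re}
\big(\nabla V_\xi\otimes\overline{\nabla V_\xi}\big)\dd\nu(\xi).
\]
\end{proposition}

\begin{proof}
The first formula follows from Lemma \ref{la:fourier} and Tonelli's theorem. For the
second, use $\int\nabla_\bx P(\bx,y)\dd y=0$ and
$\operatorname{Re}(f_\xi(y)\overline{f_\xi(y')})=1-\frac12|f_\xi(y)-f_\xi(y')|^2$ to get
\[
\operatorname{Re}\big(\nabla V_\xi\otimes\overline{\nabla V_\xi}\big)
=-\frac12\iint\nabla_\bx P(\bx,y)\otimes\nabla_\bx P(\bx,y')\,
|f_\xi(y)-f_\xi(y')|^2\dd y\dd y' .
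\]
Now integrate in $\xi$. Fubini's theorem applies since $u\in L^p_\sigma$.
\end{proof}

\section{Monotonicity: Proof of Theorem \ref{th:mono} and Corollary \ref{co:tangent}}
\label{s:mono}

\begin{proposition}\label{pr:stress}
Let $u$ be stationary in $\Omega$ and $B_{3R}(x_0)\subset\Omega$. Regard
$S=S_u\dd\bx$ as a matrix-valued measure, extended by zero to $\{z\le0\}$, and let
$\mu\coloneqq\tr S$. Then for all $a\in\R^n$ and $\phi\in C_c^\infty(\bB_R(x_0))$,
\begin{equation}\label{eq:stress}
\int\big[(n-\sigma)\phi+(\bx-a)\cdot\nabla\phi\big]\dd\mu
=2\int\nabla\phi\cdot\mathrm dS\,(\bx-a).
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{pr:repr}, Lemma \ref{la:extvar} applies to $f_\xi$ for
$\nu$-a.e.\ $\xi$. By \eqref{eq:extcompare}, both integrands in that lemma have
$L^1$-norm at most $C(\phi,a)\,Q(f_\xi,\Omega)$, which is $\nu$-integrable. We may
thus integrate in $\xi$. The left-hand side becomes $\iint|\delta u|^pq_X\dd K$,
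which vanishes by stationarity. The right-hand side becomes $c_*$ times the
difference of the two sides of \eqref{eq:stress}.
\end{proof}

We state the next step for measures, since it is needed in that form in Section
\ref{s:sing}.

\begin{lemma}\label{la:measure}
Let $S$ be a finite measure on $\bB_R(a)$ with values in the positive semidefinite
matrices, let $\mu=\tr S$, and assume \eqref{eq:stress} for all
$\phi\in C_c^\infty(\bB_R(a))$. Then for $0<r<\rho\le R$,
\[
\rho^{\sigma-n}\mu(\bB_\rho(a))-r^{\sigma-n}\mu(\bB_r(a))
=2\int_{\bB_\rho(a)\setminus\bB_r(a)}
\frac{(\bx-a)\cdot\mathrm dS\,(\bx-a)}{|\bx-a|^{n-\sigma+2}} .
\]
\end{lemma}

\begin{proof}
Let $a=0$. The functions $F(r)\coloneqq\mu(\bB_r)$ and
$H(r)\coloneqq\int_{\bB_r\setminus\{0\}}|\bx|^{-2}\,\bx\cdot\mathrm dS\,\bx$ are
nondecreasing and left-continuous. For $g\in C_c^\infty(0,R)$, the choice
$\phi(\bx)=\int_{|\bx|}^\infty g$ in \eqref{eq:stress} gives
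\[
(n-\sigma)\int gF\dd r-\int rg\dd F=-2\int rg\dd H .
\]
Thus $\mathrm d(r^{\sigma-n}F)=2r^{\sigma-n}\mathrm dH$ as measures. Integrate over
$[r,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mono}]
Since $\nu\ge0$, Proposition \ref{pr:repr} shows that $S_u$ is positive
semidefinite. Applying \eqref{eq:extcompare} to $f_\xi$ and integrating against
$\nu$ gives \eqref{eq:compare}. Proposition \ref{pr:stress} and Lemma
\ref{la:measure} with $a=x_0$ give \eqref{eq:mono}.
\end{proof}

Observe that $\Theta_u$ does not change when a constant is added to $u$, and that
$\Theta_{u(x_0+\rho\,\cdot)}(0,r)=\Theta_u(x_0,\rho r)$.

\begin{lemma}[Homogeneity of limits]\label{la:homog}
Let $u_k\colon\R^n\to\R^L$ be stationary in $B_{R_k}$, where $R_k\to\infty$. Assume
that $u_k\to u$ a.e.\ and that $\Theta_{u_k}(0,R)-\Theta_{u_k}(0,r)\to0$ for all
$0<r<R$. Then $u$ is $0$-homogeneous.
\end{lemma}

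\begin{proof}
Let $V_{k,\xi}$ and $V_\xi$ be the extensions of $e^{\ii\xi\cdot u_k}$ and
$e^{\ii\xi\cdot u}$. By dominated convergence, $\nabla V_{k,\xi}\to\nabla V_\xi$
pointwise in $\{z>0\}$. By \eqref{eq:mono}, Proposition \ref{pr:repr} and Fatou's
lemma,
\[
\int\int_{\bB_R^+\setminus\bB_r^+}z^{1-\sigma}
\frac{|\bx\cdot\nabla V_\xi|^2}{|\bx|^{n-\sigma+2}}\dd\bx\dd\nu(\xi)=0
\qquad\forall\,0<r<R .
\]
So $V_\xi$ is $0$-homogeneous for $\nu$-a.e.\ $\xi$, and so is its boundary value.
For each $\tau>0$, Lemma \ref{la:fourier} now gives $|u(\tau x)-u(x)|^p=0$ for
a.e.\ $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:tangent}]
Let $u_k\coloneqq u(x_0+r_k\,\cdot)$. For every $R>0$, the numbers
$\Theta_{u_k}(0,R)$ converge to the same finite limit $\lim_{r\to0}\Theta_u(x_0,r)$.
By \eqref{eq:compare}, $(u_k)$ is eventually bounded in $W^{s,p}$ on each ball. Hence
a subsequence converges in $L^p_{\rm loc}$ and a.e. Lemma \ref{la:homog} applies to
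any such limit.
\end{proof}

\section{H\"older regularity for small energy}\label{s:eps}

The goal of this section is the following theorem, in which $u$ need not be
stationary.

\begin{theorem}\label{th:eps}
There are $\eps_0,\alpha>0$, depending only on $n,s,p,\cN$, with the following
property. If $u\colon\R^n\to\cN$ is $W^{s,p}$-harmonic in $B_2$ and
\[
r^{\sigma-n}[u]^p_{W^{s,p}(B_r(x))}\le\eps_0^p\qquad\forall B_r(x)\subset B_2,
\]
then $u\in C^\alpha_{\rm loc}(B_1)$.
\end{theorem}

We argue by blow-up, normalizing by the $\BMO$-seminorm. The limits are handled by
the monotonicity formula.

\begin{lemma}[Liouville]\label{la:liouville}
Let $v\in W^{s,p}_{\rm loc}\cap\BMO(\R^n,\R^L)$ satisfy
\begin{equation}\label{eq:free}
\iint J(\delta v)\cdot\delta\phi\dd K=0\qquad\forall\phi\in C_c^\infty(\R^n,\R^L).
\end{equation}
Then $v$ is constant.
\end{lemma}

\begin{proof}
By the John--Nirenberg inequality, the maps $v_R\coloneqq v(R\,\cdot)-(v)_{B_R}$ are
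bounded in $L^2_\sigma$, uniformly in $R>0$. In particular $v$ has finite energy in
every ball. By density, \eqref{eq:free} holds for compactly supported
$\phi\in W^{s,p}$. By convexity, $v$ minimizes the energy under such perturbations,
so it is stationary in every ball.

Test the equation for $v_R$ with $\eta^pv_R$, where $\eta\in C_c^\infty(B_3,[0,1])$
equals $1$ on $B_2$. From \eqref{eq:cutoff} and Young's inequality,
\[
\iint\eta_+^p|\delta v_R|^p\dd K
\lesssim\iint\big(|v_R(x)|+|v_R(y)|\big)^p|\delta\eta|^p\dd K
\lesssim\|v_R\|_{L^p_\sigma}^p .
\]
Together with \eqref{eq:compare}, this gives
\begin{equation}\label{eq:cacc}
\Theta_v(0,R)\lesssim E(v_R,B_2)\lesssim\|v_R\|^p_{L^p_\sigma}\le C(v).
\end{equation}
By scaling, $\sup_RE(v_R,B_\rho)<\infty$ for each $\rho$. Hence $v_{R_j}\to v_\infty$
a.e.\ for some $R_j\to\infty$. Since $p<2$, the bound in $L^2_\sigma$ shows that the
convergence also holds in $L^p_\sigma$. On the pairs with one point in $B_\rho$, the
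functions $J(\delta v_{R_j})$ are bounded in $L^{p'}(\mathrm dK)$ and converge a.e.,
hence weakly. Thus $v_\infty$ has finite energy in every ball and solves
\eqref{eq:free}. Since $\Theta_v(0,\cdot)$ is nondecreasing and bounded, $v_\infty$ is
$0$-homogeneous by Lemma \ref{la:homog}.

Test the equation for $v_\infty$ with $\eta v_\infty$, where now
$0\le\eta\in C_c^\infty$ is any radial function:
\[
\iint\big(\eta(x)+\eta(y)\big)|\delta v_\infty|^p\dd K
=-\iint|\delta v_\infty|^{p-2}\,\delta\big(|v_\infty|^2\big)\,\delta\eta\dd K .
\]
Both integrals converge absolutely, by H\"older's inequality. In polar coordinates,
the involution $(r\omega,r'\omega')\mapsto(r\omega',r'\omega)$ preserves $\mathrm dK$
and $\delta\eta$, and it exchanges $v_\infty(x)$ with $v_\infty(y)$. So the
right-hand side vanishes and $v_\infty$ is constant. Its mean over $B_1$ is zero,
hence $v_\infty=0$.

Now \eqref{eq:cacc} gives $\Theta_v(0,R_j)\to0$. By monotonicity
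$\Theta_v(0,\cdot)\equiv0$, and $v$ is constant by \eqref{eq:compare}.
\end{proof}

The $\BMO$-normalization does not bound the energy, so we need good tangential test
fields. Moving frames are the classical tool \cite{Helein,Bethuel}. We build ours by
parallel transport from coarse to fine scales, in the manner of Tao's caloric gauge
\cite{Tao}. The same transport unrolls $u$ to a map $w$ into $\R^m$, which is
Cartan's development.

\begin{lemma}[Unrolling]\label{la:roll}
There is $\lambda_0\in(0,1)$ with the following property. Let
$u\in W^{s,p}(B_2,\cN)$ satisfy
\[
[u]_{\BMO(B_2)}\le\lambda\le\lambda_0,\qquad[u]_{W^{s,p}(B_2)}\le\eps\le1 .
\]
Then there are $e\in W^{s,p}(B_1,\R^{L\times m})$, whose columns form an orthonormal
basis of $T_u\cN$ a.e., a map $w\in W^{s,p}(B_1,\R^m)$, a constant matrix $e_0$, and
functions $G,H\ge0$ on $B_1\times B_1$ such that
\begin{gather}
|(\delta e)^T\delta u|\le G\,|\delta u|,\qquad
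\|G\|_{L^p(\mathrm dK)}\lesssim\lambda\eps,\label{eq:G}\\
|\delta w-e(x)^T\delta u|+|\delta u|^3\le H,\qquad
\|H\|_{L^p(\mathrm dK)}\lesssim\lambda^2\eps,\label{eq:H}\\
\|e-e_0\|_{L^q(B_1)}\lesssim\lambda^{1/2},\qquad
\|w\|_{L^q(B_1)}\lesssim\lambda\qquad\forall q<\infty .\label{eq:Lq}
\end{gather}
\end{lemma}

\begin{proof}
\underline{Extension.} Let $\rho_z$ be a standard mollifier supported in $B_z$. Fix a
smooth $\chi\colon(0,\infty)\to[0,1]$ with $\chi=1$ on $(0,\frac12]$ and $\chi=0$ on
$[1,\infty)$. On $B_1\times(0,\infty)$ define
\[
U(x,z)\coloneqq\pi_\cN\big(\chi(z)\,u*\rho_z(x)+(1-\chi(z))(u)_{B_2}\big).
\]
The argument of $\pi_\cN$ lies within $C\lambda$ of $\cN$, so $U$ is well defined and
smooth if $\lambda_0$ is small. It equals a constant $U_0$ for $z\ge1$, and
$U(x,z)\to u(x)$ a.e.\ as $z\to0$. The function $\beta\coloneqq z|\nabla U|$ is
bounded by a constant times the mean oscillation of $u$ on $B_z(x)$ if
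$z\le\frac12$, and on $B_2$ if $\frac12\le z\le1$. Write
\[
\|F\|_q^q\coloneqq\int_{B_1}\int_0^\infty|F(x,z)|^q\frac{\mathrm dz}{z^{1+\sigma}}\dd x .
\]
Then $\beta\lesssim\lambda$, and $\|\beta\|_p\lesssim\eps$ by Jensen's inequality and
Fubini's theorem. Hence
\begin{equation}\label{eq:beta}
\|\beta\|_q^q\lesssim\lambda^{q-p}\eps^p\qquad\forall q\in[p,\infty).
\end{equation}
We have $\|F(\cdot,t\,\cdot)\|_q=t^{\sigma/q}\|F\|_q$ and $0<\sigma/q<1$ for these
$q$. By Minkowski's inequality, the operators
\[
\mathcal AF(x,z)\coloneqq\int_1^\infty F(x,tz)\frac{\mathrm dt}{t^2},\qquad
\mathcal BF(x,z)\coloneqq\int_0^1F(x,tz)\frac{\mathrm dt}t
\]
are therefore bounded for $\|\cdot\|_q$. Also, $\mathcal A$ is bounded on $L^\infty$.

\underline{Transport.} Let the columns of $e_0$ be an orthonormal basis of
$T_{U_0}\cN$. Let $\be(x,z)$ be its parallel transport along $z\mapsto U(x,z)$, and
let $W$ solve $\partial_zW=\be^T\partial_zU$. Here $\be=e_0$ and $W=0$ for $z\ge1$.
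We have $\be^T\partial_z\be=0$. Differentiating $\Pi(U)\be=\be$ shows that in every
direction
\begin{equation}\label{eq:normalpart}
|(I-\Pi(U))\,\mathrm d\be|\lesssim|\mathrm dU| .
\end{equation}
For $j=1,\dots,n$ set $A_j\coloneqq\be^T\partial_j\be$ and
$\Gamma_j\coloneqq\partial_jW-\be^T\partial_jU$. Both vanish for $z\ge1$. Since the
columns of $\partial_z\be$ are normal to $\cN$,
\[
\partial_zA_j=(\partial_z\be)^T\partial_j\be-(\partial_j\be)^T\partial_z\be,\qquad
\partial_z\Gamma_j=A_j^T\,\be^T\partial_zU ,
\]
and only the normal part of $\partial_j\be$ enters the first formula. So
$|\partial_zA_j|\lesssim|\nabla U|^2$. Integrating from $z$ to $\infty$,
\begin{equation}\label{eq:AGamma}
z|A_j|\lesssim\mathcal A(\beta^2)\lesssim\min\{\lambda^2,\lambda\,\mathcal A\beta\},
\qquad z|\Gamma_j|\lesssim\lambda^2\mathcal A\beta .
\end{equation}

\underline{Proof of \eqref{eq:Lq}.} The length
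$g(x)\coloneqq\int_0^1|\partial_zU(x,z)|\dd z$ is at most $\mathcal B\beta(x,z)$ for
all $z\ge1$. By \eqref{eq:beta}, $\|g\|_{L^q(B_1)}\lesssim\lambda^{1/2}$ for $q\ge2p$,
and hence for all $q<\infty$. In particular the limits $e(x)\coloneqq\be(x,0+)$ and
$w(x)\coloneqq W(x,0+)$ exist a.e. We have $|\be-e_0|\lesssim g$, and therefore
$|w-e_0^T(u-U_0)|\lesssim g^2$. Since $\|u-U_0\|_{L^q(B_1)}\lesssim\lambda$ by the
John--Nirenberg inequality, \eqref{eq:Lq} follows.

\underline{Proof of \eqref{eq:G} and \eqref{eq:H}.} For $x,y\in B_1$, let $\gamma$ be
the polygonal path through $(x,0)$, $(x,|x-y|)$, $(y,|x-y|)$, $(y,0)$. Set
\[
\ell\coloneqq\int_\gamma|\mathrm dU|,\qquad
h_1\coloneqq\int_\gamma|\be^T\mathrm d\be|,\qquad
h_2\coloneqq\int_\gamma|\mathrm dW-\be^T\mathrm dU| .
\]
The vertical segments contribute nothing to $h_1$ and $h_2$. To $\ell$ they contribute
at most $\mathcal B\beta(x,|x-y|)+\mathcal B\beta(y,|x-y|)$. A change of variables
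shows that, uniformly in $t\in[0,1]$,
\[
\iint_{B_1\times B_1}\big|F\big(x+t(y-x),|x-y|\big)\big|^q\dd K\lesssim\|F\|_q^q .
\]
So \eqref{eq:beta} and \eqref{eq:AGamma} give $h_1\lesssim\lambda^2$ and, with norms in
$L^p(B_1\times B_1,\mathrm dK)$,
\begin{equation}\label{eq:lh}
\|\ell^{\,i}\|\lesssim\lambda^{i-1}\eps\quad(i=1,2,3),\qquad
\|h_1\|\lesssim\lambda\eps,\qquad\|h_2\|\lesssim\lambda^2\eps .
\end{equation}
Clearly $|\delta u|\le\ell$. Split
$\mathrm d\be=\be\,(\be^T\mathrm d\be)+(I-\Pi(U))\,\mathrm d\be$. By
\eqref{eq:normalpart}, $|\delta e|\lesssim h_1+\ell$, so $e\in W^{s,p}$. Along $\gamma$
we have $|e(x)^T(I-\Pi(U))|\lesssim\ell$, so the same splitting yields
\begin{equation}\label{eq:holonomy}
|e(x)^T\be-I|\lesssim h_1+\ell^2\qquad\text{on }\gamma .
\end{equation}
Integrating $e(x)^T\mathrm dU-\be^T\mathrm dU=(e(x)^T\be-I)\,\be^T\mathrm dU$ over
$\gamma$, we find
\[
|\delta w-e(x)^T\delta u|\lesssim h_2+\ell(h_1+\ell^2)
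\lesssim h_2+\lambda^2\ell+\ell^3 .
\]
With \eqref{eq:lh} this proves \eqref{eq:H}, and also $w\in W^{s,p}$. Finally,
\[
(\delta e)^T\delta u=\big(I-e(y)^Te(x)\big)e(x)^T\delta u
-e(y)^T\big(I-\Pi(u(x))\big)^2\delta u .
\]
By \eqref{eq:holonomy}, the first term is at most $C(h_1+\ell^2)|\delta u|$. The second
is at most $C|\delta u|^3$, by \eqref{eq:normal} and
$|e(y)^T(I-\Pi(u(x)))|\lesssim|\delta u|$. So \eqref{eq:G} holds with
$G=C(h_1+\ell^2)$.
\end{proof}

\begin{proposition}\label{pr:step}
There are $\Lambda>1$ and $\eps_0>0$ with the following property. Let
$u\colon\R^n\to\cN$ be $W^{s,p}$-harmonic in $B_\Lambda$, let $\lambda>0$, and assume
\begin{align*}
R^{\sigma-n}[u]^p_{W^{s,p}(B_R)}&\le\eps_0^p&&\forall R\in[1,\Lambda],\\
[u]_{\BMO(B_R)}&\le\lambda\max\{1,R/\Lambda\}^{s/2}&&\forall R\ge1 .
\end{align*}
Then $\fint_{B_1}|u-(u)_{B_1}|\le\lambda/2$.
\end{proposition}

\begin{proof}
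Suppose that the claim fails for $\Lambda=k$ and $\eps_0=1/k$, with maps $u_k$ and
numbers $\lambda_k$, for every $k\ge2$. By Poincar\'e's inequality,
$\lambda_k\lesssim1/k$. Put $v_k\coloneqq(u_k-(u_k)_{B_1})/\lambda_k$. Then
$\fint_{B_1}|v_k|>\frac12$, and the John--Nirenberg inequality gives
\begin{equation}\label{eq:growth}
\Big(\fint_{B_R}|v_k|^q\Big)^{1/q}\lesssim R^{s/2}\qquad\forall R\ge1,\ q<\infty .
\end{equation}
In particular $(v_k)$ is bounded in $L^p_\sigma$.

Fix $R\ge1$ and let $k$ be large. Constants may now depend on $R$, and we mostly drop
the index $k$. Lemma \ref{la:roll}, rescaled to $B_{8R}$ and with $\eps=C/k$, provides
$e,w,G,H$ on $B\coloneqq B_{4R}$. Since $[v]_{W^{s,p}(B)}\lesssim(k\lambda)^{-1}$,
H\"older's inequality gives
\begin{equation}\label{eq:error}
\iint_{B\times B}|\delta v|^{p-1}\Big(G+\frac H\lambda\Big)\dd K
\lesssim(k\lambda)^{1-p}\,\frac\lambda k=k^{-p}\lambda^{2-p}\le k^{-p}.
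\end{equation}
The last step uses $p\le2$.

Let $\zeta\in W^{s,p}\cap L^\infty(\R^n,\R^m)$ be supported in $B_{2R}$. Set
$\hat e(x,y)\coloneqq e(x)$ if $x\in B$, and $\hat e(x,y)\coloneqq e(y)$ if $x\notin B$,
$y\in B$. Then
$\delta(e\zeta)=\hat e\,\delta\zeta+\mathbf 1_{B\times B}\,(\delta e)\,\zeta(y)$. Testing
\eqref{eq:EL} with $e\zeta$ and using \eqref{eq:G} and \eqref{eq:error}, we obtain
\begin{equation}\label{eq:almost}
\Big|\iint J(\delta v)\cdot\hat e\,\delta\zeta\dd K\Big|
\lesssim k^{-p}\|\zeta\|_{L^\infty}.
\end{equation}

\underline{A weighted energy bound.} We use a truncation, as is usual for systems with
measure data, see e.g.\ \cite{KM}. Let
\[
\tilde w\coloneqq\frac w\lambda,\qquad T(a)\coloneqq\frac a{\sqrt{1+|a|^2/k^2}},\qquad
\zeta\coloneqq\eta^p\,T(\tilde w),
\]
where $\eta\in C_c^\infty(B_{2R},[0,1])$ equals $1$ on $B_R$. Then $|\zeta|\le k$, so
the right-hand side of \eqref{eq:almost} is bounded. On $B\times B$ put
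\[
b\coloneqq|\tilde w(x)|+|\tilde w(y)|,\qquad\kappa\coloneqq(1+b^2/k^2)^{-3/2},
\]
and put $\kappa\coloneqq1$ elsewhere. By \eqref{eq:Lq}, $\tilde w$ is bounded in every
$L^q(B)$, $q<\infty$.

Averaging $\nabla T$ over a segment gives $\delta T(\tilde w)=M\,\delta\tilde w$ with a
symmetric matrix $M$ satisfying $\kappa I\le M\le I$. By \eqref{eq:H} and
\eqref{eq:normal},
\[
\delta v\cdot e(x)\,\delta T(\tilde w)
\ge\kappa|e(x)^T\delta v|^2-|\delta v|\frac H\lambda
\ge\kappa|\delta v|^2-C|\delta v|\frac H\lambda .
\]
With \eqref{eq:cutoff}, $|T(a)|\le|a|$ and Young's inequality, we get on $B\times B$
\[
J(\delta v)\cdot\hat e\,\delta\zeta\ge\tfrac12\kappa\,\eta_+^p|\delta v|^p
-C|\delta v|^{p-1}\frac H\lambda-C\kappa^{1-p}b^p|\delta\eta|^p .
\]
The second term on the right is controlled by \eqref{eq:error}. The third is at most
$C(1+b)^{4p}|x-y|^p$ in absolute value, so its integral is bounded. The pairs outside
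$B\times B$ contribute to \eqref{eq:almost} at most
\[
C\int_{B_{2R}}\int_{\R^n\setminus B}|\tilde w(x)|\,
\frac{(|v(x)|+|v(y)|)^{p-1}}{|y|^{n+\sigma}}\dd y\dd x\lesssim1 .
\]
Hence $\iint_{B\times B}\kappa\,\eta_+^p|\delta v|^p\dd K\lesssim1$. Let $\mathcal C_R$
be the set of pairs with at least one point in $B_R$. Using the bound in $L^p_\sigma$
for the pairs outside $B\times B$, we conclude that
\begin{equation}\label{eq:weighted}
\iint_{\mathcal C_R}\kappa\,|\delta v_k|^p\dd K\lesssim1 .
\end{equation}

\underline{Compactness.} We have $\kappa^{-1}\le(1+b)^3$ on $B\times B$. By H\"older's
inequality and \eqref{eq:weighted},
\[
\iint_{B_R\times B_R}\frac{|\delta v_k|}{|x-y|^{n+s/2}}\dd x\dd y
\lesssim\Big(\iint_{B_R\times B_R}
\frac{\kappa^{-1/(p-1)}}{|x-y|^{n-sp'/2}}\dd x\dd y\Big)^{1/p'}\lesssim1 .
\]
The embedding $W^{s/2,1}(B_R)\subset L^1(B_R)$ is compact, and $R$ was arbitrary. So a
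subsequence of $(v_k)$ converges a.e.\ and in $L^1_{\rm loc}(\R^n)$ to a map $v_\infty$
with
\begin{equation}\label{eq:limit}
[v_\infty]_{\BMO(\R^n)}\le1,\qquad(v_\infty)_{B_1}=0,\qquad
\fint_{B_1}|v_\infty|\ge\tfrac12 .
\end{equation}

\underline{The limit equation.} Fix $R$ again. By \eqref{eq:Lq}, along a further
subsequence $\kappa\to1$ a.e., and $e$ converges a.e.\ in $B$ to a constant matrix
$e_\infty$. Fatou's lemma and \eqref{eq:weighted} give $E(v_\infty,B_R)<\infty$.

Let $\zeta\in C_c^\infty(B_R,\R^m)$ and write the integrand in \eqref{eq:almost} as
\[
\big(\kappa^{1/p'}J(\delta v_k)\big)\cdot\big(\kappa^{-1/p'}\hat e\,\delta\zeta\big).
\]
The first factor is bounded in $L^{p'}(\mathcal C_R,\mathrm dK)$ and converges a.e.,
hence weakly, to $J(\delta v_\infty)$. The measure $|\delta\zeta|^p\mathrm dK$ is finite
and its marginals have bounded densities, so $\kappa^{-1}$ is bounded in every $L^q$ of
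this measure. By Vitali's theorem, the second factor converges to
$e_\infty\delta\zeta$ in $L^p(\mathrm dK)$. Thus
\[
\iint J(\delta v_\infty)\cdot e_\infty\,\delta\zeta\dd K=0 .
\]
By \eqref{eq:normal},
$|(I-\hat e\hat e^T)\delta v_k|\lesssim\lambda_k|\delta v_k|^2$ on $\mathcal C_R$, so
$e_\infty e_\infty^T\delta v_\infty=\delta v_\infty$ there. Choosing
$\zeta=e_\infty^T\phi$, we see that $v_\infty$ solves \eqref{eq:free}. By Lemma
\ref{la:liouville} it is constant, which contradicts \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:eps}]
Take $\Lambda,\eps_0$ from Proposition \ref{pr:step} and let $\theta\coloneqq1/\Lambda$.
For $x_0\in B_1$ set
\[
\omega(\rho)\coloneqq[u]_{\BMO(B_\rho(x_0))},\qquad
\Psi(R)\coloneqq\sup_{\rho\ge R}(R/\rho)^{s/2}\omega(\rho)\le\operatorname{diam}\cN .
\]
We may assume that $u$ is not constant, so $\Psi>0$. Let $R\le1$ and
$B_r(x)\subset B_{\theta R}(x_0)$. For $t\ge1$ we have
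$B_{tr}(x)\subset B_{t\theta R}(x_0)$, hence
$[u]_{\BMO(B_{tr}(x))}\le\Psi(R)\max\{1,t/\Lambda\}^{s/2}$. Also
$B_{\Lambda r}(x)\subset B_2$. So Proposition \ref{pr:step} applies to
$u(x+r\,\cdot)$ with $\lambda=\Psi(R)$. Taking the supremum over $B_r(x)$ gives
$\omega(\theta R)\le\frac12\Psi(R)$. Treating $\rho\le\theta R$ and $\rho\ge\theta R$
separately, we obtain
\[
\Psi(\theta^2R)\le\max\{\tfrac12,\theta^{s/2}\}\,\Psi(R).
\]
By iteration, $\omega(r)\lesssim r^\alpha$ for some $\alpha>0$, uniformly in $x_0$.
Campanato's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:line}]
Here $\sigma=n$. By absolute continuity of the integral, the hypothesis of Theorem
\ref{th:eps} holds after rescaling around any point of $\Omega$.
\end{proof}

\section{The singular set: Proof of Theorem \ref{th:partial}}\label{s:sing}

Let $u$ be as in Theorem \ref{th:partial}. By \eqref{eq:mono}, the density
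$\Theta_u(x)\coloneqq\lim_{r\to0}\Theta_u(x,r)$ exists and is upper semicontinuous. So
for $\eps_1>0$ the set
\[
\Sigma\coloneqq\{x\in\Omega:\Theta_u(x)\ge\eps_1\}
\]
is relatively closed. If $x_0\notin\Sigma$, choose $r$ with $B_{3r}(x_0)\subset\Omega$
and $\Theta_u(x_0,r)<\eps_1$. For every $B_\rho(x)\subset B_{r/6}(x_0)$, Theorem
\ref{th:mono} gives
\[
\rho^{\sigma-n}[u]^p_{W^{s,p}(B_\rho(x))}\lesssim\Theta_u(x,3\rho)
\le\Theta_u(x,r/2)\le2^{n-\sigma}\Theta_u(x_0,r)\lesssim\eps_1 .
\]
We fix $\eps_1$ so small that Theorem \ref{th:eps} applies. Then $u$ is locally
H\"older continuous in $\Omega\setminus\Sigma$.

The function $g(x)\coloneqq\int_{\R^n}|\delta u|^p|x-y|^{-n-\sigma}\dd y$ lies in
$L^1(\Omega)$. By \eqref{eq:compare},
$\limsup_{r\to0}r^{\sigma-n}\int_{B_r(x)}g>0$ for all $x\in\Sigma$. For an integrable
function the set of such points is $\mathcal H^{n-\sigma}$-null
\cite[Section 2.4.3]{EG}. Hence $\mathcal H^{n-\sigma}(\Sigma)=0$.

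Let $d\coloneqq\lfloor n-\sigma\rfloor$. The remaining bounds say that
$\dim_{\mathcal H}\Sigma\le d$, and that $\Sigma$ is locally finite if $d=0$. We follow
the Federer--Almgren argument \cite[Section 3.4]{Simon}. As in \cite{Lin}, we apply it to
limits of the energy measures, so that no strong convergence of maps is needed.

\begin{lemma}[Tangent measures]\label{la:cone}
Let $x_0\in\Sigma$ and $r_k\to0$. After passing to a subsequence, there is a
$0$-homogeneous function $\vartheta\colon\R^n\to[0,\Theta_u(x_0)]$ such that:
\begin{enumerate}
\item if $y_k\to y$, then $\limsup_k\Theta_u(x_0+r_ky_k)\le\vartheta(y)$;
\item $Z\coloneqq\{\vartheta=\Theta_u(x_0)\}$ is a linear subspace;
\item if $\vartheta\ge\eps_1$ on a $j$-dimensional disc, then $j\le d$. In particular
$\dim Z\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_k\coloneqq u(x_0+r_k\,\cdot)$. By monotonicity, the measures $S_{u_k}\dd\bx$ have
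eventually bounded mass on each ball. A subsequence converges weakly-$*$ to a positive
semidefinite measure $S$ on $\R^{n+1}$. With $\mu\coloneqq\tr S$, identity
\eqref{eq:stress} holds for all $a\in\R^n$ and $\phi\in C_c^\infty(\R^{n+1})$. By Lemma
\ref{la:measure}, $\vartheta(y,r)\coloneqq r^{\sigma-n}\mu(\bB_r(y))$ is nondecreasing in
$r$ for every $y\in\R^n$. Let $\vartheta(y)$ be its limit as $r\to0$.

Weak convergence gives $\vartheta(0,r)=\Theta_u(x_0)$ for all but countably many $r$,
hence for all $r$. Comparing large balls, $\vartheta(y,r)\le\Theta_u(x_0)$ for all $y$
and $r$. If $y_k\to y$ and $0<r<\rho$, then
\[
\limsup_k\Theta_u(x_0+r_ky_k)\le\limsup_k\Theta_{u_k}(y_k,r)
\le r^{\sigma-n}\mu(\bB_\rho(y)).
\]
Letting $r\uparrow\rho$ and then $\rho\to0$ proves (1).

For $y\in Z$, the function $\vartheta(y,\cdot)$ is constant. By Lemma \ref{la:measure}
and semidefiniteness, the vector measure $\mathrm dS\,(\bx-y)$ vanishes. Then
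\eqref{eq:stress} says that $t^{n-\sigma}\int\phi(y+t(\bx-y))\dd\mu$ does not depend on
$t>0$. Thus $\vartheta$ is invariant under dilations about any point of $Z$. Since
$0\in Z$, the function $\vartheta$ is $0$-homogeneous. Also, $Z$ contains the line
through any two of its points, which proves (2).

In the situation of (3), for small $r$ there are at least $cr^{-j}$ disjoint balls of
radius $r$ centered on the disc. Each has $\mu$-measure at least $\eps_1r^{n-\sigma}$.
Since $\mu$ is locally finite, $j\le n-\sigma$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:partial}]
Fix $\gamma\in(0,\frac18)$. We claim that each $x_0\in\Sigma$ admits $i\in\mathbb N$ such
that, for all $r\le1/i$, the set
\[
\{y\in\Omega\cap\overline{B_r(x_0)}:\Theta_u(y)\ge\Theta_u(x_0)-1/i\}
\]
lies within distance $\gamma r$ of some affine $d$-plane. If not, there are radii
$r_i\le1/i$ at which this fails. Apply Lemma \ref{la:cone} to them. We find
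$y_i\in\overline{B_1}$ with $\operatorname{dist}(y_i,Z)\ge\gamma$ and
$\Theta_u(x_0+r_iy_i)\ge\Theta_u(x_0)-1/i$. By (1), any limit point of $(y_i)$ lies in
$Z$, a contradiction.

Let $A_{i,l}$ be the set of $x_0\in\Sigma$ for which the claim holds with $i$ and
$l/i\le\Theta_u(x_0)<(l+1)/i$. These countably many sets cover $\Sigma$. For
$x_0\in A_{i,l}$ and $r\le1/i$, the set $A_{i,l}\cap B_r(x_0)$ is covered by
$C(n)\gamma^{-d}$ balls of radius $4\gamma r$ centered in $A_{i,l}$. Iterating this
covering gives
\[
\dim_{\mathcal H}\Sigma\le\frac{\log(C(n)\gamma^{-d})}{\log(1/(4\gamma))}.
\]
As $\gamma\to0$ we obtain $\dim_{\mathcal H}\Sigma\le d$.

Suppose that points $x_k\in\Sigma\setminus\{x_0\}$ converge to $x_0\in\Omega$, and apply
Lemma \ref{la:cone} with $r_k=|x_k-x_0|$. By (1) and homogeneity, $\vartheta\ge\eps_1$ on
a ray, so $d\ge1$ by (3). Hence $\Sigma$ is locally finite if $d=0$. The examples showing
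optimality are in Corollary \ref{co:sharp}.
\end{proof}

\section{Spirals: Proof of Theorem \ref{th:spiral}}\label{s:examples}

In this section $1<p<\infty$ and $\sigma=sp<2$. We call a map \emph{entire} if it is
stationary and $W^{s,p}$-harmonic in every ball.

\begin{lemma}[Adding variables]\label{la:dummy}
If $u\colon\R^l\to\cN$ is entire and $n>l$, then so is $(x',x'')\mapsto u(x')$ on
$\R^l\times\R^{n-l}$.
\end{lemma}

\begin{proof}
The kernels $K_n(h)\coloneqq|h|^{-n-\sigma}$ satisfy $\int K_n(h)\dd h''=cK_l(h')$ and
$\int\nabla K_n(h)\dd h''=(c\nabla K_l(h'),0)$. In particular the new map has finite
energy in balls. With $h=x-y$,
\[
q_XK_n(h)=\big(\Div X(x)+\Div X(y)\big)K_n(h)+\delta X\cdot\nabla K_n(h).
\]
In \eqref{eq:inner} and \eqref{eq:EL}, integrate first in $x''$ at fixed $h''$, and then
in $h''$. The result is $c$ times the corresponding expression on $\R^l$, with the test
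fields $\int X'\dd x''$ and $\Pi(u)\int\phi\dd x''$.
\end{proof}

On $\R^2\setminus\{0\}$ we write $x=e^{t+\ii\theta}$ and
$Y=(t,\theta)\in\R\times(\R/2\pi\mathbb Z)$. With $c_0\coloneqq1-\sigma/2>0$,
\[
\mathrm dK=e^{c_0(t+t')}\,\mathsf k(Y-Y')\dd Y\dd Y',\qquad
\mathsf k(t,\theta)\coloneqq(2\cosh t-2\cos\theta)^{-1-\sigma/2}.
\]
For equivariant maps, being entire reduces to one scalar condition.

\begin{lemma}\label{la:equivariant}
Let $u\colon\R^2\setminus\{0\}\to\cN$ be a smooth submersion. Assume that
$|u(Y)-u(Y')|^p=F(Y-Y')$ for a function $F$ that is even in $\theta$, and that
\begin{equation}\label{eq:balance}
\int\partial_tF(Y)\,\sinh(c_0t)\,\mathsf k(Y)\dd Y=0 .
\end{equation}
Then $u$ is entire.
\end{lemma}

\begin{proof}
The lengths $|\partial_tu|$ and $|\partial_\theta u|$ are constant, so
$|\nabla u(x)|\le C/|x|$. Hence
$\int|\delta u|^p|x-y|^{-2-\sigma}\dd y\le C|x|^{-\sigma}$, and $u$ has finite energy in
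balls. Also $|\nabla F(Y)|\le C\min\{1,|Y|^{p-1}\}$, so the integrals below converge
absolutely.

Let $\zeta\in C_c^\infty(\R^2\setminus\{0\})$ and
$\partial\in\{\partial_t,\partial_\theta\}$. Differentiating the identity that defines
$F$ in $Y$ and in $Y'$, we get
\[
p\,J(\delta u)\cdot\delta(\zeta\,\partial u)
=\partial F(Y-Y')\,\big(\zeta(Y)-\zeta(Y')\big).
\]
Integrating first at fixed $Y-Y'$ gives
\[
p\iint J(\delta u)\cdot\delta(\zeta\,\partial u)\dd K
=-2\int\zeta\,e^{2c_0t}\dd Y\,\int\partial F(Y)\sinh(c_0t)\,\mathsf k(Y)\dd Y .
\]
This vanishes for $\partial_\theta$ by parity, and for $\partial_t$ by
\eqref{eq:balance}. Since $u$ is a submersion, \eqref{eq:EL} holds for all smooth tangent
fields with compact support in $\R^2\setminus\{0\}$. Applied to $X\cdot\nabla u$, it shows
that \eqref{eq:inner} vanishes for $X\in C_c^\infty(\R^2\setminus\{0\},\R^2)$.

It remains to cross the origin. Let $\chi_\rho=\chi(\cdot/\rho)$, where
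$\chi\in C_c^\infty$ is radial and equals $1$ near $0$. Since
$[\chi_\rho]^p_{W^{s,p}}=C\rho^{2-\sigma}$, we have $\chi_\rho\Pi(u)\phi\to0$ in $W^{s,p}$
as $\rho\to0$. So \eqref{eq:EL} holds for all $\phi\in C_c^\infty(\R^2,\R^L)$. For
$X\in C_c^\infty(\R^2,\R^2)$ write
\[
X=(1-\chi_\rho)X+\chi_\rho\,(X-X(0))+\chi_\rho X(0).
\]
The first field contributes $0$ to \eqref{eq:inner}. The second has bounded gradient and
shrinking support, so its contribution tends to $0$. For the third, $q_X$ is odd under
$(x,y)\mapsto(-x,-y)$ while $|\delta u|$ is even, so it contributes $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spiral}]
By Lemma \ref{la:dummy} it suffices to treat $n=2$. For $\alpha,\eps>0$, $b\in[0,1]$ and
an integer $k\ge1$, consider the map into $\C^4=\R^8$
\[
u\coloneqq\Big(e^{\ii k\theta},\ \eps\sqrt{1-b}\,e^{\ii\alpha t},\
\eps\sqrt b\,e^{\ii\alpha t}\cos k\theta,\ \eps\sqrt b\,e^{\ii\alpha t}\sin k\theta\Big).
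\]
It is a submersion onto an embedded two-torus $\cN$. We have $u(e^\tau x)=O_\tau u(x)$,
where $O_\tau$ multiplies the last three coordinates by $e^{\ii\alpha\tau}$. The tangent
maps at $0$ are therefore the maps $O_\tau u$, and none of them is $0$-homogeneous.

Moreover $|u(Y)-u(Y')|^p=\psi(Y-Y')^{p/2}$, where
\[
\psi(t,\theta)=2-2\cos k\theta+2\eps^2\big(1-(1-b+b\cos k\theta)\cos\alpha t\big).
\]
After division by $p\alpha\eps^2$, condition \eqref{eq:balance} reads
\[
I(k,\eps,b)\coloneqq\int\psi^{\frac p2-1}\,(1-b+b\cos k\theta)\,g_\alpha\dd Y=0,
\qquad g_\alpha\coloneqq\sin(\alpha t)\sinh(c_0t)\,\mathsf k .
\]
The function $t\sinh(c_0t)\,\mathsf k$ is nonnegative. It is integrable, being
$O(|Y|^{-\sigma})$ near $0$ and $O(|t|e^{-\sigma|t|})$ at infinity. It dominates
$|g_\alpha|/\alpha$ and is the limit of $g_\alpha/\alpha$ as $\alpha\to0$. So we can fix
$\alpha$ with $\int g_\alpha>0$.

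Since $p>2$, the function $I(k,\cdot,\cdot)$ is continuous on $[0,1]^2$, including at
$\eps=0$. By the Riemann--Lebesgue lemma,
\[
\lim_{k\to\infty}I(k,0,b)=\int g_\alpha\dd Y\cdot
\frac1{2\pi}\int_0^{2\pi}(2-2\cos\theta)^{\frac p2-1}(1-b+b\cos\theta)\dd\theta .
\]
This limit is positive for $b=0$. It is negative for $b=1$, because for $p>2$ the weight
$(2-2\cos\theta)^{p/2-1}$ is a strictly decreasing function of $\cos\theta$. Fix $k$ large
and then $\eps>0$ small, so that $I(k,\eps,0)>0>I(k,\eps,1)$. Then $I(k,\eps,b)=0$ for some
$b\in(0,1)$, and $u$ is entire by Lemma \ref{la:equivariant}.
\end{proof}

The same two lemmas show that the dimension bounds in Theorem \ref{th:partial} are
attained.

\begin{corollary}\label{co:sharp}
The following maps $\R^n\to\mathbb S^1$ are entire:
\begin{itemize}
\item $(\operatorname{sign}x_1,0)$, if $\sigma<1$;
\item $(x_1,x_2)/|(x_1,x_2)|$, if $\sigma<2$ and $n\ge2$.
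\end{itemize}
They are discontinuous on sets of dimension $n-1$ and $n-2$, respectively.
\end{corollary}

\begin{proof}
By Lemma \ref{la:dummy} we may take $n=1$ and $n=2$, respectively. The first map has finite
energy in intervals since $\sigma<1$. Its increments are orthogonal to all tangent fields,
so \eqref{eq:EL} holds. An inner variation moves the jump to $\tau X(0)$, so the energy in
$(-R,R)$ is even in $\tau$ and its derivative at $0$ vanishes. For the second map, Lemma
\ref{la:equivariant} applies with $\partial_tF=0$.
\end{proof}

\end{document}
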